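# Influence maximization with full-adoption feedback has a constant adaptivity gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the adaptivity gap of influence maximization in the independent cascade model with full-adoption feedback is at most 42 on every directed graph, under any cardinality or matroid constraint. The best previous bounds were $O(\log n/\log\log n)$ for directed graphs on $n$ vertices and $5\sqrt k$ for undirected graphs with $k$ seeds. This settles, up to the value of the constant, a question of Chen and Peng (2019). We also show that under arbitrary downward-closed constraints allowing at most $k$ seeds, the worst-case gap is $\Theta(\log k)$.

## 1. Introduction

### 1.1 The problem

An instance is a finite directed graph $G$ on a vertex set $V$ of size $n$, with a probability $p_e$ on each arc and a weight $w_v\ge0$ on each vertex. The classical case is $w\equiv1$. Each arc $e$ is *live* with probability $p_e$, independently, and is otherwise *dead*.

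We write $S\to u$ if a live path, possibly of length zero, leads from $S$ to $u$. A set of *seeds* activates every vertex it reaches. Put

$$\sigma(S)=\sum_u w_u\,\mathbb P(S\to u),\qquad \sigma(v\mid S)=\sigma(S\cup\{v\})-\sigma(S)=\sum_u w_u\,\mathbb P(v\to u,\ S\not\to u).$$

The function $\sigma$ is monotone and submodular [KKT03].

A *policy* $\pi$ works in rounds. In each round it seeds a set of vertices, called a *batch*, and then observes the state of every arc whose tail is active. This is *full-adoption feedback* [GK11]. The usual sequential policies have batches of size one. Policies that see only the vertices reached by each seed are a special case.

Let $S_\pi$ be the random set of seeds and let $x_v=\mathbb P(v\in S_\pi)$. Let $\sigma(\pi)$ be the expected weight activated by $\pi$. This differs from $\mathbb E\,\sigma(S_\pi)$, which evaluates the chosen seeds on an independent realization of the arcs.

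Given a constraint on the seed set, the *adaptivity gap* is $\max_\pi\sigma(\pi)/\max_S\sigma(S)$, where $\pi$ and $S$ must obey the constraint. The standard constraint is a budget of $k$ seeds.

### 1.2 Previous results

Peng and Chen [PC19] proved a constant gap under the weaker *myopic* feedback and left full-adoption feedback open. For full-adoption feedback the following was known.

* Chen and Peng [CP19] proved constant upper bounds for arborescences and one-directional bipartite graphs, and a lower bound of $e/(e-1)$. They asked for the gap on general graphs.
* D'Angelo, Poddar and Vinci [DPV23] proved the upper bound $\min\{k,\lceil n^{1/3}\rceil\}$ for general graphs.
* The best bounds are due to de Azevedo and Hennebelle [AH26], who call the question a major open problem. They prove $O(\log n/\log\log n)$ for directed graphs, $5\sqrt k$ for undirected graphs (also under matroids of rank $k$), and $2$ for bi-directed forests. They also prove the lower bound $(3+\sqrt5)/2\approx2.618$ for directed graphs.

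No constant bound was known even for undirected graphs, which are the case $p_{uv}=p_{vu}$.

### 1.3 New results

**Theorem 1.** For every instance and every policy $\pi$:

* **(a)** If $\sum_vx_v\le k$, then $k$ steps of the non-adaptive greedy algorithm give a set $S$ with $\sigma(S)\ge\sigma(\pi)/42$.
* **(b)** If $S_x$ contains each vertex $v$ independently with probability $x_v$, then $\mathbb E\,\sigma(S_x)\ge\sigma(\pi)/42$.
* **(c)** If $S_\pi$ is always independent in a given matroid on $V$, then some independent set $S$ has $\sigma(S)\ge\sigma(\pi)/42$.

So the worst-case adaptivity gap lies between $2.618$ and $42$. We do not determine its exact value. Theorem 1 follows from one inequality.

**Theorem 2.** For every instance, every policy $\pi$ and every $S\subseteq V$,

$$\sigma(\pi)\le 37\,\sigma(S)+16\sum_v x_v\,\sigma(v\mid S).$$

For undirected graphs, [AH26] prove an inequality of this form with coefficients $4\sqrt{\sum_v x_v}$ and $2$.

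We also determine the order of the gap under general constraints.

**Theorem 3.**

* **(a)** Every policy with at most $r$ rounds satisfies $\sigma(\pi)\le16\ln(r+1)\,\mathbb E\,\sigma(S_\pi)$. Hence the gap is at most $16\ln(k+1)$ under any constraint that allows at most $k$ seeds.
* **(b)** There are unit-weight instances with downward-closed constraints whose gap is $\Omega(\log n)$, and hence $\Omega(\log k)$.

By contrast, for monotone submodular probing of independent items, the gap is at most 2 under every prefix-closed constraint [BSZ19].

### 1.4 Method and credit

We adopt the ghost comparison that Li, Liu and Zhang [LLZ25] used for stochastic probing with subadditive objectives. As in [GNS17, BSZ19], they replay a random path of the decision tree on an independent *ghost* realization. They summarize a long run by a short greedy label. They control the mismatch between the real and ghost realizations with a potential on the decision tree, and they pay only the logarithm of the number of labels.

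Their theorems do not apply here, because the cascades of different seeds are dependent. Our proof has two parts, the first of which resembles their argument.

1. **Ghost comparison (Section 2).** For a fixed target vertex, the label is the round in which it becomes active. An entropy potential shows that an $r$-round policy loses only $O(\log r)$ against the ghost.
2. **Greedy compression (Section 3).** If the loss is already known to be at most $K$, then any policy can be replaced by $O(K)$ greedy batches.

Together these turn a loss of $K$ into a loss of $O(\log K)$. Iterating removes all dependence on $n$ and $k$.

Repeated batches in the residual graph appear in [EKM21] and in the depletion argument of [AH26]. Exploring backwards from a target is the reverse-reachability viewpoint of [BBCL14]. The deduction of Theorem 1 from Theorem 2 uses the standard greedy and Poisson-clock arguments [V07, AN16].

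We use two published results.

* **Harris's inequality** [H60]. Under a product measure on $\{0,1\}^N$, if $f$ is increasing and $g$ is decreasing, then $\mathbb E[fg]\le\mathbb Ef\cdot\mathbb Eg$.
* **Pipage rounding** [CCPV11], used only for Theorem 1(c). If $f$ is monotone submodular and $x$ lies in a matroid polytope, then some independent set $S$ has $f(S)\ge\mathbb Ef(S_x)$.

**Conventions.** Seeding an active vertex changes neither the cascade nor the feedback. Dropping such seeds only shrinks $S_\pi$, so we assume that policies seed only inactive vertices. Theorems 2 and 3(a) are preserved under mixtures of policies, so we prove them for deterministic policies. A policy stops at histories of probability zero, so it is defined on every configuration. We write $G-R$ for the instance induced on $V\setminus R$.

## 2. Comparing a run with a ghost realization

Throughout this section, fix a vertex $u$ and a deterministic policy with at most $r\ge1$ rounds.

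### 2.1 The decision tree

Let $\mathcal H$ be the set of nodes of the decision tree at which $u$ is inactive and another round is played. For $h\in\mathcal H$, let $R_h$ be the active set and let $T_h\subseteq V\setminus R_h$ be the next batch. Define

$$E_h=\{\text{the run visits }h\},\qquad F_h=\{T_h\to u\text{ in }G-R_h\}.$$

The event $E_h$ prescribes exactly the states of the arcs with tail in $R_h$. On $E_h$, all arcs leaving $R_h$ are dead. The event $F_h$ is increasing and depends only on arcs of $G-R_h$. Hence **$E_h$ and $F_h$ are independent under every product measure**.

The event $E_h\cap F_h$ says that $u$ is activated in the round played at $h$. These events partition the event $\mathcal A$ that the policy activates $u$. Therefore

$$A:=\mathbb P(\mathcal A)=\sum_{h\in\mathcal H}\mathbb P(E_h)\,\mathbb P(F_h).\tag{1}$$

In any configuration, at most $r$ of the events $E_h$ occur.

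### 2.2 Backward exploration

For the analysis we reveal arcs in an order unrelated to the policy. Let $N$ be the number of arcs, and start with $Y_0=\{u\}$. At step $t=0,\dots,N-1$, examine the first unexamined arc $e=(z,y)$ with $y\in Y_t$ and $z\notin Y_t$. If it is live, put $Y_{t+1}=Y_t\cup\{z\}$. Otherwise put $Y_{t+1}=Y_t$.

If there is no such arc, the step is idle and contributes zero to all sums below. Every vertex of $Y_t$ reaches $u$ along examined live arcs inside $Y_t$. The final set $Y_N$ consists of all vertices that reach $u$.

Let $\mathbb P_t$ be the conditional law after $t$ steps. It is the product measure with the examined arcs frozen. Let $\mathbb P_t^0$ and $\mathbb P_t^1$ be obtained by also forcing the next arc $e=(z,y)$ to be dead or live, respectively. We suppress the dependence of $e,z,y$ on $t$. For an event $X$, put

$$\nabla_tX=\mathbb P^1_t(X)-\mathbb P^0_t(X),\qquad \nu_t=p_e(1-p_e).$$

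The increments of the martingales $\mathbb P_t(X)$ and $\mathbb P_t(X')$ have conditional covariance $\nu_t\nabla_tX\,\nabla_tX'$. Thus

$$\mathbb E\big[\mathbb P_N(X)\,\mathbb P_N(X')\big]=\mathbb P(X)\,\mathbb P(X')+\mathbb E\sum_t\nu_t\,\nabla_tX\,\nabla_tX'.\tag{2}$$

On $E_h$, no vertex of $R_h$ reaches $u$. Consequently,

$$\mathbb P_t(E_h)>0\ \text{ or }\ \mathbb P_t^0(E_h)>0\quad\Longrightarrow\quad R_h\cap Y_t=\emptyset.\tag{3}$$

Each step affects at most one of $E_h$ and $F_h$:

$$\begin{aligned}
z\notin R_h&\ \Longrightarrow\ E_h\text{ does not depend on }e;\\
z\in R_h&\ \Longrightarrow\ F_h\text{ does not depend on }e,\text{ and }\mathbb P_t^1(E_h)=0.
\end{aligned}\tag{4}$$

The last assertion holds because $z$ reaches $u$ under $\mathbb P_t^1$.

### 2.3 The overlap lemma

On the left side of the next inequality, $E_h$ is evaluated on the real arcs and $F_h\cap B$ on an independent ghost copy.

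**Lemma 4.** Let $h\in\mathcal H$, $Q\subseteq R_h$ and $S\subseteq V\setminus Q$. Put $B=\{S\to u\text{ in }G-Q\}$. Then

$$\mathbb P(E_h)\,\mathbb P(F_h\cap B)\le\mathbb P(E_h\cap F_h\cap B)+\mathbb E\sum_t\nu_t\,\mathbf 1[z\in R_h]\;\mathbb P_t^0(E_h\cap F_h)\;\nabla_tB.$$

*Proof.* Put $X=F_h\cap B$. Suppose that $\mathbb P_N(E_h)>0$. By (3), $Y_N$ avoids $R_h$. So $X$ holds exactly when both $T_h$ and $S$ meet $Y_N$, and $\mathbb P_N(X)\in\{0,1\}$. Hence $\mathbb P_N(E_h)\mathbb P_N(X)=\mathbb P_N(E_h\cap X)$ in all cases. Now (2) and (4) give

$$\mathbb P(E_h)\,\mathbb P(X)=\mathbb P(E_h\cap X)+\mathbb E\sum_t\nu_t\,\mathbf 1[z\in R_h]\,\mathbb P_t^0(E_h)\,\nabla_tX.$$

Since $E_h$ and $F_h$ are independent under $\mathbb P^0_t$, it suffices to prove

$$\nabla_tX\le\mathbb P_t^0(F_h)\,\nabla_tB\tag{5}$$

whenever $z\in R_h$ and $\mathbb P^0_t(E_h)>0$. If $z\in Q$, neither $F_h$ nor $B$ depends on $e$, and both sides vanish. So assume $z\notin Q$.

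Work under $\mathbb P_t^0$. Let $W$ be the set of vertices that reach $u$ in $G-Q$. By (3), $Y_t\subseteq W$. Let $\Pi$ be the event that $B$ fails but would hold if $e$ were made live. As $F_h$ does not depend on $e$,

$$\nabla_tB=\mathbb P_t^0(\Pi),\qquad\nabla_tX=\mathbb P_t^0(F_h\cap\Pi).$$

Since $y\in W$, the event $\Pi$ holds exactly when $S\cap W=\emptyset$ and $S\to z$ in $G-Q-W$.

Condition on $W$ and on the states of all arcs of $G-Q$ with head in $W$. This determines $F_h$, because every live path to $u$ in $G-R_h$ lies inside $W$.

Under this conditioning, the arcs of $G-Q-W$ are independent with their *original* probabilities. Indeed, the conditioning involves only arcs with head in $W$, and every arc frozen in $\mathbb P_t^0$ has its head in $Y_t\subseteq W$. So the conditional probability of $\Pi$ is $\eta(W)$, where for a fixed set $U$,

$$\eta(U)=\mathbf 1\big[(S\cup\{z\})\cap U=\emptyset\big]\cdot\mathbb P(S\to z\text{ in }G-Q-U).$$

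The function $\eta$ decreases with $U$, and $W$ grows with the set of live arcs. Hence $\eta(W)$ is decreasing, while $F_h$ is increasing. Harris's inequality gives

$$\nabla_tX=\mathbb E_t^0[\mathbf 1_{F_h}\,\eta(W)]\le\mathbb P_t^0(F_h)\,\mathbb E_t^0[\eta(W)]=\mathbb P_t^0(F_h)\,\nabla_tB.$$

This is (5). ∎

### 2.4 The entropy bound

At step $t$, write

$$m_h=\mathbb P_t^0(E_h),\qquad\gamma_h=\mathbb P_t^0(F_h),\qquad b_h=\nabla_tF_h\ge0,$$

and define

$$\mathcal H_t=\{h\in\mathcal H:\ z\notin R_h,\ m_h>0\},\qquad I_t=\sum_{h\in\mathcal H_t}\frac{m_h\,b_h^2}{\gamma_h+b_h+1/r}.$$

Put $L=(1+1/r)\ln(r+1)-1$. Since $\ln(r+1)/r\le\ln2<3/4$,

$$L\le\ln(r+1)-\tfrac14.\tag{6}$$

**Lemma 5.** $\ \mathbb E\sum_t\nu_tI_t\le2LA$.

*Proof.* Let $\psi(s)=(s+1/r)\ln(1+rs)-s$. Then $\psi(0)=\psi'(0)=0$, $\psi(1)=L$ and $\psi''(s)=1/(s+1/r)$. By convexity, $0\le\psi(s)\le Ls$ on $[0,1]$. Consider the potential

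$$\Psi_t=\sum_{h\in\mathcal H}\mathbb P_t(E_h)\,\psi\big(\mathbb P_t(F_h)\big).$$

We use (4) to bound the expected change of each term in step $t$.

If $z\in R_h$, the second factor does not change and the first is a martingale. The expected change is zero.

If $z\notin R_h$, the first factor stays equal to $m_h$. The argument of $\psi$ makes a martingale step of variance $\nu_tb_h^2$ within $[\gamma_h,\gamma_h+b_h]$. On this interval $\psi''\ge1/(\gamma_h+b_h+1/r)$. By Taylor's theorem, the expected change is at least

$$\frac{\nu_t\,m_hb_h^2}{2(\gamma_h+b_h+1/r)}.$$

Summing over $h$ and $t$, and using $\Psi_0\ge0$, we obtain

$$\tfrac12\,\mathbb E\sum_t\nu_tI_t\le\mathbb E\,\Psi_N\le L\sum_h\mathbb E\big[\mathbb P_N(E_h)\,\mathbb P_N(F_h)\big]=L\sum_h\mathbb P(E_h\cap F_h)=LA.\qquad∎$$

### 2.5 Policies with few rounds

**Proposition 6.** For every deterministic policy $\pi$ with at most $r$ rounds and every $S\subseteq V$,

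$$\sigma(\pi)\le\sum_vx_v\,\sigma(v\mid S)+2\sqrt{\ln(r+1)\,\sigma(\pi)\,\sigma(S)}.$$

*Proof.* Fix $u$, and put

$$B=\{S\to u\},\qquad M=\mathbb P(B),\qquad D=\sum_h\mathbb P(E_h)\,\mathbb P(F_h\cap B).$$

The event $F_h$ implies that some $v\in T_h$ reaches $u$ in $G$. Each vertex is seeded at most once in a run. So by (1),

$$A-D=\sum_h\mathbb P(E_h)\,\mathbb P(F_h\setminus B)\le\sum_vx_v\,\mathbb P(v\to u,\ S\not\to u).\tag{7}$$

To bound $D$, define

$$a_t=\sum_{h\in\mathcal H_t}m_hb_h,\qquad a_t'=\sum_{h:\,z\in R_h}\mathbb P_t^0(E_h\cap F_h).$$

Applying (4) to the partition of $\mathcal A$ into the events $E_h\cap F_h$ gives $\nabla_t\mathcal A=a_t-a_t'$. The exploration determines $B$, so (2) yields

$$\mathbb P(\mathcal A\cap B)=AM+\mathbb E\sum_t\nu_t(a_t-a_t')\nabla_tB,\qquad \mathbb E\sum_t\nu_t(\nabla_tB)^2=M(1-M).$$

Sum Lemma 4 over $h$, with $Q=\emptyset$. The terms containing $a_t'$ cancel:

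$$D\le\mathbb P(\mathcal A\cap B)+\mathbb E\sum_t\nu_ta_t'\nabla_tB=AM+\mathbb E\sum_t\nu_ta_t\nabla_tB.\tag{8}$$

For $h\in\mathcal H_t$ we have $m_h(\gamma_h+b_h)=\mathbb P_t^1(E_h\cap F_h)$, and these numbers sum to at most 1. Also $\sum_hm_h\le r$. By Cauchy–Schwarz,

$$a_t^2\le I_t\sum_{h\in\mathcal H_t}m_h(\gamma_h+b_h+1/r)\le2I_t.$$

Lemma 5 therefore gives $\mathbb E\sum_t\nu_ta_t^2\le4LA$. Starting from (8) and applying Cauchy–Schwarz twice more,

$$D\le\sqrt M\Big(A\sqrt M+\sqrt{4LA}\,\sqrt{1-M}\Big)\le\sqrt{M(A^2+4LA)}\le2\sqrt{\ln(r+1)\,AM}.$$

The last step uses $A\le1$ and (6).

Add this bound to (7), multiply by $w_u$, and sum over $u$. Writing $A_u$ and $M_u$ for the values belonging to $u$, we have $\sum_uw_u\sqrt{A_uM_u}\le\sqrt{\sigma(\pi)\sigma(S)}$. This proves the proposition. ∎

The sum in Proposition 6 has coefficient exactly 1. This is what allows us to apply it arbitrarily many times with a bounded total loss.

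## 3. Greedy compression and the constant gap

Fix costs $c_v\ge0$, and write $c(T)=\sum_{v\in T}c_v$. For an induced subinstance $H$ of $G$, with influence function $\sigma_H$, define the optimal adaptive profit

$$\Phi(H)=\max_\pi\big[\sigma_H(\pi)-\mathbb E\,c(S_\pi)\big]\ge0.$$

The maximum is over all policies on $H$, with no limit on seeds or rounds.

**Lemma 7.** If a deterministic policy $\tau$ on $H$ ends with active set $R$, then

$$\Phi(H)\le\sigma_H(\tau)+\mathbb E\,\Phi(H-R).$$

*Proof.* Let $\pi$ attain $\Phi(H)$, and run $\pi$ and $\tau$ separately on the same realization. Condition on the final history of $\tau$ and on the states of all arcs entering $R$. Now all arcs incident to $R$ are fixed, and no live arc leaves $R$. The arcs of $H-R$ keep their original law.

For any seed set $T$, the vertices it activates outside $R$ are exactly those reached from $T\setminus R$ in $H-R$. So a policy on $H-R$ can simulate $\pi$. It seeds the part of each batch that lies outside $R$, and computes the rest of the feedback from the fixed arcs. It pays no more than $\pi$ and misses weight at most $w(R)$.

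The conditional expected profit of $\pi$ is therefore at most $w(R)+\Phi(H-R)$. Take expectations. ∎

Call $S\subseteq V(H)$ **$\lambda$-saturated in $H$** if $\sigma_H(v\mid S)\le\lambda c_v$ for all $v\in V(H)$.

For $0<\lambda\le1$ and $K\ge1$, call the pair $(\lambda,K)$ **valid** if

$$\Phi(H)\le K\,\sigma_H(S)\quad\text{for every induced subinstance $H$ and every $\lambda$-saturated set $S$ in $H$.}$$

Decreasing $\lambda$ or increasing $K$ preserves validity.

**Lemma 8.** The pair $(1,n)$ is valid.

*Proof.* Given a history with active set $R$, a batch $T$ has expected gain $\sigma_{H-R}(T)\le\sum_{v\in T}\sigma_H(\{v\})$. So the profit of any policy is at most $\sum_vx_v(\sigma_H(\{v\})-c_v)$. If $S$ is 1-saturated, then

$$\sigma_H(\{v\})-c_v\le\sigma_H(S)+\sigma_H(v\mid S)-c_v\le\sigma_H(S).$$

Finally, $\sum_vx_v\le n$. ∎

**Lemma 9 (self-improvement).** Let $(\lambda,K)$ be valid, let $0<\delta<1$, and let $r\ge1$ be an integer. Then $\big((1-\delta)\lambda,\,K'\big)$ is valid, where

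$$K'=\frac{4\ln(r+1)}{\delta^2\,\big(1-\exp(-r/K)\big)}.$$

*Proof.* For each induced subinstance $H'$, construct a greedy batch $T(H')$. Start with $T=\emptyset$. While some vertex has $\sigma_{H'}(v\mid T)>\lambda c_v$, add the first such vertex to $T$. The final set is $\lambda$-saturated in $H'$. Summing the marginal gains shows that

$$\lambda\,c(T(H'))\le\sigma_{H'}(T(H')).\tag{9}$$

Fix $H$. Let $\tau$ be the $r$-round policy that seeds $T(H-R)$ when the active set is $R$. Let $R_i$ be its active set after $i$ rounds, and put $s_i=\mathbb E\,w(R_i)$.

Apply the validity of $(\lambda,K)$ in $H-R_i$, and then Lemma 7 to the first $i$ rounds of $\tau$:

$$s_{i+1}-s_i=\mathbb E\,\sigma_{H-R_i}\big(T(H-R_i)\big)\ge\frac{\mathbb E\,\Phi(H-R_i)}K\ge\frac{\Phi(H)-s_i}K.$$

Since $s_0=0$ and $K\ge1$, it follows that

$$s_r\ge\big(1-\exp(-r/K)\big)\,\Phi(H).\tag{10}$$

Summing (9) over the rounds gives $\lambda\,\mathbb E\,c(S_\tau)\le s_r$. Let $S$ be $(1-\delta)\lambda$-saturated in $H$. Then

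$$\sum_v\mathbb P(v\in S_\tau)\,\sigma_H(v\mid S)\le(1-\delta)\lambda\,\mathbb E\,c(S_\tau)\le(1-\delta)s_r.$$

Proposition 6, applied to $\tau$ on $H$, now gives $\delta s_r\le2\sqrt{\ln(r+1)\,s_r\,\sigma_H(S)}$. Therefore

$$s_r\le4\delta^{-2}\ln(r+1)\,\sigma_H(S).$$

Together with (10), this gives $\Phi(H)\le K'\sigma_H(S)$. ∎

**Proof of Theorem 2.** Choose $J\ge6$ with $10^J\ge n$. By Lemma 8, $(1,10^J)$ is valid.

For $j=J,J-1,\dots,6$, apply Lemma 9 with $K=r=10^j$ and $\delta=2^{1-j}$. Each application gives

$$K'=\frac{4\ln(10^j+1)}{1-\exp(-1)}\,4^{j-1}\le15j\cdot4^{j-1}\le10^{j-1},$$

because $15j\le2.5^{\,j-1}$ for $j\ge6$. Moreover,

$$\prod_{j\ge6}(1-2^{1-j})\ge1-\sum_{j\ge6}2^{1-j}=\tfrac{15}{16}.$$

So $(15/16,\,10^5)$ is valid, whatever the value of $n$.

Apply Lemma 9 three more times, each with $r=3K$, using $1-\exp(-3)>0.95$:

| Valid pair | $\delta$ | Upper bound on $\ln(r+1)$ | New valid pair |
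|---|---|---|---|
| $(15/16,\ 10^5)$ | $1/5$ | $12.62$ | $(3/4,\ 1330)$ |
| $(3/4,\ 1330)$ | $1/2$ | $8.30$ | $(3/8,\ 140)$ |
| $(3/8,\ 140)$ | $5/6$ | $6.05$ | $(1/16,\ 37)$ |

Thus $(1/16,37)$ is valid for every choice of costs.

Given $S\subseteq V$, choose $c_v=16\,\sigma(v\mid S)$. Then $S$ is $\frac1{16}$-saturated in $G$. So every policy satisfies

$$\sigma(\pi)-16\sum_vx_v\,\sigma(v\mid S)\le\Phi(G)\le37\,\sigma(S).\qquad∎$$

**Proof of Theorem 1.** Put $\beta=(1-\exp(-37/16))/37$. Then $\beta>0.9/37>1/42$.

(a) Let $S_0=\emptyset$, and obtain $S_{i+1}$ from $S_i$ by adding a vertex of largest marginal value. Theorem 2 gives

$$\sigma(\pi)\le37\,\sigma(S_i)+16k\big(\sigma(S_{i+1})-\sigma(S_i)\big).$$

The numbers $d_i=\sigma(\pi)/37-\sigma(S_i)$ are non-increasing and satisfy $d_{i+1}\le(1-\frac{37}{16k})d_i$. If $d_k\le0$, we are done. Otherwise all $d_i$ are positive and $d_k\le\exp(-37/16)\,d_0$. This says that $\sigma(S_k)\ge\beta\,\sigma(\pi)$.

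(b) Give each vertex $v$ an independent Poisson clock of rate $x_v$. Let $S(t)$ be the set of vertices whose clock has rung by time $t$, and put $f(t)=\mathbb E\,\sigma(S(t))$. By Theorem 2,

$$f'(t)=\mathbb E\sum_vx_v\,\sigma(v\mid S(t))\ge\frac{\sigma(\pi)-37f(t)}{16}.$$

Since $f(0)=0$, we get $f(1)\ge\beta\,\sigma(\pi)$. The set $S(1)$ contains each $v$ independently with probability $1-\exp(-x_v)\le x_v$. By monotonicity, $\mathbb E\,\sigma(S_x)\ge f(1)$.

(c) The vector $x$ is an average of indicator vectors of independent sets, so it lies in the matroid polytope. Apply (b) and pipage rounding. ∎

## 4. Arbitrary constraints

### 4.1 Proof of Theorem 3(a)

Fix $u$ and use the notation of Section 2. Let $\omega$ be the real realization and $\omega'$ an independent ghost. Count the rounds of the real run that succeed on the ghost:

$$Z=\sum_{h\in\mathcal H}\mathbf 1[\omega\in E_h]\,\mathbf 1[\omega'\in F_h].$$

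By (1), $\mathbb EZ=A$. If $Z>0$, then $S_\pi(\omega)$ reaches $u$ in $\omega'$. We will prove

$$\mathbb EZ^2\le16\ln(r+1)\,A.\tag{11}$$

By Cauchy–Schwarz, (11) gives $\mathbb P(Z>0)\ge A/(16\ln(r+1))$. Multiplying by $w_u$ and summing over $u$ then proves the inequality in Theorem 3(a). The statement about the gap follows because every value of $S_\pi$ is feasible and a policy with at most $k$ seeds needs at most $k$ rounds.

Write $h\prec h'$ if $h$ is a proper ancestor of $h'$. Then

$$\mathbb EZ^2=A+2\sum_{h\prec h'}\mathbb P(E_{h'})\,\mathbb P(F_{h'}\cap F_h).$$

For $h\prec h'$ we have $E_{h'}\cap F_h=\emptyset$, since otherwise $u$ would already be active at $h'$. Apply Lemma 4 at $h'$, with $Q=R_h$ and $S=T_h$, so that $B=F_h$. This gives

$$\mathbb EZ^2\le A+2\,\mathbb E\sum_t\nu_t\sum_{h\in\mathcal H_t}b_h\sum_{h'\succ h,\ z\in R_{h'}}\mathbb P_t^0(E_{h'}\cap F_{h'}).\tag{12}$$

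Nodes $h\notin\mathcal H_t$ contribute nothing, because for them $b_h=0$ or $m_h=0$.

Fix a step $t$ and run the policy under $\mathbb P_t^0$. Let $\mathcal C$ be the event that, at the end of some round, $z$ is active and $u$ is not. For $h\in\mathcal H_t$, put $\alpha_h=\mathbb P_t^0(\mathcal C\mid E_h)$, and let

$$J_t=\sum_{h\in\mathcal H_t}m_hb_h\alpha_h.$$

The events in the innermost sum of (12) are disjoint and contained in $E_h\cap\mathcal C$. Hence

$$\mathbb EZ^2\le A+2\,\mathbb E\sum_t\nu_tJ_t.\tag{13}$$

We claim that $J_t\le4I_t$. Let $h\in\mathcal H_t$. By (3), the arc $e$ lies in $G-R_h$, and its head reaches $u$ there. So $b_h$ is the $\mathbb P_t^0$-probability that $T_h$ reaches $z$ but not $u$ in $G-R_h$.

Given $E_h$, consider the conditional probability of $\mathcal C$ after the round at $h$. This random variable has mean $\alpha_h$, and there are three cases.

* With probability $\gamma_h$, the round activates $u$. The value is 0.
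* With probability $b_h$, the round activates $z$ but not $u$. The value is 1.
* Otherwise, the run either stops, with value 0, or moves to a child $h'\in\mathcal H_t$, with value $\alpha_{h'}$.

Its variance is at least $\gamma_h\alpha_h^2+b_h(1-\alpha_h)^2$. Its second moment is $b_h+\sum_{h'}(m_{h'}/m_h)\alpha_{h'}^2$, where $h'$ ranges over the children of $h$ in $\mathcal H_t$. Comparing these gives

$$m_h\alpha_h^2+m_h(\gamma_h+b_h)\alpha_h^2\le2m_hb_h\alpha_h+\sum_{h'}m_{h'}\alpha_{h'}^2.$$

Sum this over all $h\in\mathcal H_t$ in rounds $i,\dots,r$. The child terms telescope, leaving

$$\sum_{h\text{ in round }i}m_h\alpha_h^2+\sum_{h\text{ in rounds}\,\ge i}m_h(\gamma_h+b_h)\alpha_h^2\le2J_t.$$

Taking $i=1$ gives $\sum_hm_h(\gamma_h+b_h)\alpha_h^2\le2J_t$. Averaging over $i$ gives $\frac1r\sum_hm_h\alpha_h^2\le2J_t$. By Cauchy–Schwarz,

$$J_t^2\le I_t\sum_{h\in\mathcal H_t}m_h(\gamma_h+b_h+1/r)\alpha_h^2\le4I_tJ_t,$$

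which proves the claim.

Now (13) and Lemma 5 give $\mathbb EZ^2\le(1+16L)A$. By (6), this implies (11). ∎

### 4.2 Proof of Theorem 3(b)

Take a complete binary tree of depth $d$, with all arcs directed towards the root and live with probability $p=3/4$. For a set $S$ of leaves, let $\theta(S)$ be the probability that $S$ reaches the root.

Define a policy $\pi_d$ recursively. The policy $\pi_0$ seeds the only vertex. The policy $\pi_{d+1}$ runs $\pi_d$ on the left subtree. If the root is then still inactive, it runs $\pi_d$ on the right subtree.

Let $a_d$ be the probability that $\pi_d$ activates the root, and let $q_d=\mathbb E\,\theta(S_{\pi_d})$. Then $a_0=q_0=1$ and

$$a_{d+1}=pa_d(2-pa_d).$$

This map is increasing on $[0,1]$ and fixes $8/9$. So $a_d\ge8/9$ for all $d$.

At depth $d+1$, let $X$ be the event that the left seeds reach the root in the ghost. Let $X'$ be the event that the right subtree is used. Then $\mathbb P(X)=pq_d$ and $\mathbb P(X')=1-pa_d$.

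The event $X'$ occurs whenever the top left arc is dead in the real realization, and the state of that arc is independent of $X$. Thus $\mathbb P(X\cap X')\ge(1-p)pq_d=3q_d/16$. Since the right subtree is independent of $X$ and $X'$,

$$q_{d+1}=\mathbb P(X)+\mathbb P(X'\setminus X)\,pq_d\le pq_d\Big(2-pa_d-\tfrac3{16}q_d\Big).$$

Put $y_d=q_d/a_d$. Using $q_d\ge\frac89y_d$ and $2-pa_d\le\frac43$, we get $y_{d+1}\le y_d(1-y_d/8)$. Hence $1/y_{d+1}\ge1/y_d+1/8$, and

$$q_d\le y_d\le\frac8{d+8}.$$

Declare a seed set feasible if it consists of leaves and has $\theta(S)\le16/(d+8)$. This family is downward closed. Run $\pi_d$, but stop before any seed that would violate feasibility. By Markov's inequality, an early stop has probability at most $1/2$. So this feasible policy activates the root with probability at least $\frac89-\frac12=\frac7{18}$.

Finally, attach $m=4^{d+1}$ new vertices by arcs of probability 1 leaving the root. Give all vertices unit weight, and keep the same feasible family. The adaptive value is at least $7m/18$. Every feasible set has value at most

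$$2^{d+1}+\frac{16m}{d+8}\le\frac{20m}{d+8}.$$

The gap is therefore at least $7(d+8)/360$, while $n=2^{O(d)}$. ∎

This example also shows that replaying the seeds of a single run can lose a logarithmic factor. By Theorem 1(b), sampling the seeds independently with the same marginals loses only a constant.
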